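\documentclass[a4paper,10pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem*{introtheorem}{Theorem}
\newtheorem*{introcorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\def\KK{\mathbb{K}}
\def\ZZ{\mathbb{Z}}
\def\NN{\mathbb{N}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\OO{\mathcal{O}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\divi}{div}

\title{Universality of movable cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

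\begin{document}

\begin{abstract}
We determine the convex cones that occur as rational linear
sections of movable cones of smooth projective varieties:
they are exactly the pointed, effectively closed ones.
All such cones in a given dimension occur on a single rational
variety. As applications, we identify the movable thresholds
with the nonnegative upper semicomputable real numbers and show
that movability of big line bundles is undecidable. The proof
describes base loci on weighted blow-ups of a product of
projective lines by means of a numbers game.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the possible shapes of movable cones.
For a smooth projective variety~$X$, the \emph{movable cone} is
the closed convex cone
$$
\Mov(X) \ \subseteq \ N^1(X)_\RR
$$
generated by the classes of line bundles whose base locus has
codimension at least two. Its elements are called \emph{movable}.
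It contains the ample cones of all small $\QQ$-factorial
modifications of~$X$, and it is preserved by the birational
automorphisms of $X$ that are isomorphisms in codimension one.

If $X$ is a Mori dream space, then $\Mov(X)$ is rational
polyhedral and can be read off from the Cox ring,
see~\cite{HuKe,ArDeHaLa,HaKe}. Its chamber decomposition is one
of the ingredients with which Hausen, Keicher and
Wolf~\cite{HaKeWo} compute the automorphism group of~$X$.
Beyond Mori dream spaces, one finds round cones on abelian
varieties and Tits cones with fractal boundary on Calabi--Yau
manifolds~\cite{CaOg}, and asymptotic base loci can behave
badly~\cite{Na,Le}. On the other hand, there are general
restrictions for nef cones: their boundaries lie in countable
unions of algebraic hypersurfaces~\cite{CaPe}.
On the algorithmic side, Yasuda~\cite{Ya} shows that ampleness is
decidable and that, given the Picard number, the nef and
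pseudoeffective cones can be approximated to any precision.

We show that, as far as linear sections are concerned, movable
cones obey only one restriction besides being pointed, and that
this restriction comes from computability theory.
A cone $\Sigma \subseteq \RR^r$ is a \emph{rational section} of
$\Mov(X)$ if $\Sigma = \lambda^{-1}(\Mov(X))$ for an injective
linear map $\lambda \colon \RR^r \to N^1(X)_\RR$ defined
over~$\QQ$. It is \emph{pointed} if it contains no line, and
\emph{effectively closed} if some algorithm lists open boxes with
rational vertices whose union is $\RR^r \setminus \Sigma$.
Our main result reads as follows, see Theorem~\ref{thm:main}.

\begin{introtheorem}
For every $r \ge 1$, there is a smooth projective rational
variety $X_r$, defined over $\QQ$, such that for any convex cone
$\Sigma \subseteq \RR^r$ the following are equivalent.
\begin{enumerate}
\item
$\Sigma$ is a rational section of the movable cone of some smooth
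projective variety.
\item
$\Sigma$ is a rational section of $\Mov(X_r)$.
\item
$\Sigma$ is pointed and effectively closed.
\end{enumerate}
\end{introtheorem}

The sections in~(ii) can be chosen to consist, apart from the
origin, of big classes. They include all closed pointed convex
cones that are semialgebraic over $\QQ$, see
Example~\ref{ex:semialg}, but also cones that no algorithm can
approximate. Already the case $r=2$ determines the possible
values of the \emph{movable threshold}
$$
\tau(L,D) \ := \ \sup\,\{t \ge 0; \ L + tD \in \Mov(X)\}
$$
of a movable divisor $L$ in the direction of a divisor $D$; see
Corollaries~\ref{cor:threshold} and~\ref{cor:undec} for the
following.

\begin{introcorollary}
The finite movable thresholds are exactly the nonnegative upper
semicomputable real numbers; in particular, they need not be
computable. Moreover, there is a smooth projective rational
variety on which no algorithm decides whether a given big line
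bundle is movable.
\end{introcorollary}

The proof goes through the cone of classes that are nef at a
given point. In Section~\ref{sec:local}, we consider weighted
blow-ups of $(\PP^1)^N$ at points on torus invariant curves.
Proposition~\ref{prop:criterion} says that a class in a certain
range is nef at a given fixed point exactly when a game played on
the graph of these curves never produces a negative number.
In Section~\ref{sec:encode}, we design a graph on which the game
evaluates a polynomial at all points of $\ZZ^d$.
Section~\ref{sec:mov} passes to movable cones and combines this
with the Davis--Putnam--Robinson--Matiyasevich theorem.

Several ideas are borrowed. The game is an inhomogeneous variant
of the numbers game of Mozes~\cite{Mo}, and its rule is the one
by which exponents of monomials change in resolutions of cusp
singularities~\cite{Ts}. The convexity argument of
Lemma~\ref{lem:upper} is modelled on the geometry of linear
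reflection groups~\cite{Vi}. The use of split projective bundles
goes back to Cutkosky~\cite{Cu}. Poonen~\cite{Po} earlier carried
Hilbert's tenth problem over to projective varieties by means of
discrete group actions. A model for the type of statement we
prove is the description of entropies of subshifts of finite type
by Hochman and Meyerovitch~\cite{HoMe}.

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Local nef cones of weighted blow-ups}
\label{sec:local}

Here we translate a question on base loci into a combinatorial
one. The result is Proposition~\ref{prop:criterion}.

Throughout, varieties are defined over an algebraically closed
field $\KK$ of characteristic zero, and $\|\cdot\|$ is the maximum
norm; for polynomials, it refers to the coefficients.
Let $X$ be a normal projective variety and $x \in X$.
The \emph{local nef cone}
$$
\Nef(X,x) \ \subseteq \ N^1(X)_\RR
$$
is the closed convex cone generated by the classes of effective
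Cartier divisors not passing through $x$. It contains the nef cone.

\begin{lemma}
\label{lem:basic}
Let $X$ be a normal projective variety and $x \in X$.
\begin{enumerate}
\item
If the class of a Cartier divisor $D$ lies in the interior of
$\Nef(X,x)$, then a positive multiple of $D$ has a section not
vanishing at $x$. If $X$ is smooth and the class lies in the
interior of $\Mov(X)$, then a positive multiple of $D$ has base
locus of codimension at least two.
\item
Let $\varrho \colon X' \to X$ be a birational morphism of normal
projective varieties which is an isomorphism over a neighbourhood
of $x$. Then a class $D$ lies in $\Nef(X,x)$ if and only if
$\varrho^*D$ lies in $\Nef(X',x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In~(i), the divisor $D$ is the sum of an ample $\QQ$-divisor and
a nonnegative rational combination of generators of the
respective cone. This gives the claim.

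In~(ii), only the ``if'' part needs proof. Let $A$ and $A'$ be
ample on $X$ and $X'$. For large~$m$, the sheaf
$\varrho_*\OO(-A') \otimes \OO(mA)$ is globally generated, and
thus $m\varrho^*A - A'$ has a section not vanishing at $x$.
Hence $\varrho^*A$ is an interior point of $\Nef(X',x)$.
Now approximate $D$ by rational classes $D'$ with $D'-D$ ample.
By~(i), a multiple of $\varrho^*D'$, and hence of $D'$, has a
section not vanishing at $x$.
\end{proof}

\begin{construction}[The game]
\label{constr:game}
Let $N \ge 2$, and let $\Gamma$ be a connected subgraph of the
edge graph of the cube $[0,1]^N$ which contains the origin $o$
and at least one edge. Every edge $e$ of $\Gamma$ has a
\emph{direction} $i(e) \in \{1,\ldots,N\}$. Fix rational
\emph{weights}
$$
a_{e,j} \ \ge \ 3,
\qquad\qquad
e \text{ an edge of } \Gamma, \quad j \ne i(e).
$$
Given a family $c = (c_e)$ of real \emph{constants}, the
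\emph{move} along an edge $e$ of direction $i$ is the affine
involution of $\RR^N$ that changes only the $i$-th coordinate,
according to
$$
u_i \ \mapsto \ c_e - u_i + \sum_{j \ne i} a_{e,j}u_j.
$$
Its linear part is called the \emph{linear move} along $e$.
A \emph{path} is a walk in $\Gamma$ that starts at $o$ and never
uses the same edge twice in succession. Thus, consecutive edges
of a path have different directions. For a path $w$, let
$u(w) \in \RR^N$ be the result of applying the moves along $w$ to
the zero vector. We call $c$ \emph{admissible} if
$u(w) \in \RR^N_{\ge 0}$ holds for all paths $w$.
As $u(w)$ is linear in $c$, the admissible families form a closed
convex cone.
\end{construction}

\begin{construction}[The variety]
\label{constr:Z}
Keep the setting of Construction~\ref{constr:game}, and let
$x_1,\ldots,x_N$ be the coordinates of $P := (\PP^1)^N$.
We identify a vertex $p$ of the cube with the torus fixed point
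having the local coordinates $x_{p,j}$, where $x_{p,j} := x_j$
for $p_j = 0$ and $x_{p,j} := x_j^{-1}$ for $p_j=1$.
An edge $e$ of direction $i$ with endpoint $p$ corresponds to the
line given by $x_{p,j}=0$ for all $j \ne i$. At the point
$x_i = 1$ of this line, consider the monomial valuation $v_e$ with
$$
v_e(x_i-1) \ = \ 1,
\qquad\qquad
v_e(x_{p,j}) \ = \ a_{e,j} \quad \text{for } j \ne i.
$$
Let $\pi \colon Z \to P$ be the weighted blow-up given by the
$v_e$, where $e$ runs through the edges of $\Gamma$. Then $Z$ is a
$\QQ$-factorial projective variety defined over $\QQ$. Let $E_e$ be
the multiple of the exceptional prime divisor belonging to $v_e$
such that the pullback of any divisor $F$ on $P$ is its strict
transform plus $\sum v_e(F)E_e$.

Write $C_e \subseteq Z$ for the strict transform of the line
belonging to $e$ and $G_{p,j} \subseteq Z$ for that of
$\{x_{p,j}=0\}$. The strict transform of $\{x_i=1\}$ misses $C_e$.
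Therefore, for an edge $e$ of direction $i$ with endpoint $p$,
we have
$$
E_e \cdot C_e \ = \ 1,
\qquad
G_{p,i} \cdot C_e \ = \ 1,
\qquad
G_{p,j} \cdot C_e \ = \ -a_{e,j} \quad \text{for } j \ne i.
$$
Finally, with $H := \pi^*\OO(1,\ldots,1)$ and $\delta \in \RR$, set
$$
D(\delta,c) \ := \ \delta H - \sum_e (\delta - c_e)E_e.
$$
This class has degree $c_e$ on $C_e$.
\end{construction}

\begin{proposition}
\label{prop:criterion}
In the setting of Constructions~\ref{constr:game}
and~\ref{constr:Z}, assume that $|c_e| < \delta/2$ holds for all
edges $e$ of $\Gamma$. Then we have
$$
D(\delta,c) \ \in \ \Nef(Z,o)
\quad \iff \quad
c \text{ is admissible}.
$$
\end{proposition}

\begin{example}
Let $N=2$, and let $\Gamma$ consist of two consecutive edges
$e_1,e_2$ starting at $o$. The curve $C_{e_2}$ has
self-intersection $-a$, where $a$ is the weight of $e_2$.
Admissibility means $c_{e_1} \ge 0$ and $ac_{e_1}+c_{e_2} \ge 0$.
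This is the familiar condition for $C_{e_1}$ to stay out of the
negative part of the Zariski decomposition. If $\Gamma$ has
cycles, then admissibility comprises infinitely many inequalities.
\end{example}

Two lemmas prepare the proof. The first one says that the game
tends to grow; it is used again in Section~\ref{sec:encode}.
We set $a_e := \min_j a_{e,j}$.

\begin{lemma}
\label{lem:growth}
Let $u \in \RR^N_{\ge 0}$, and assume that $U := \|u\|$ is attained
at a coordinate other than $i(e)$. Then the new coordinate
produced by the move along $e$ is at least
$$
(a_e-1)U + c_e.
$$
If this number is at least $U$, for instance if $c_e \ge 0$, then
the new vector satisfies the same assumption for every edge of
direction other than $i(e)$.
\end{lemma}

\begin{proof}
We have $u_{i(e)} \le U$ and $\sum_{j \ne i(e)} a_{e,j}u_j \ge a_eU$.
\end{proof}

\begin{lemma}
\label{lem:upper}
Let $D$ be an effective divisor on $Z$ not passing through $o$.
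Then the constants $c_e := D \cdot C_e$ are admissible.
\end{lemma}

\begin{proof}
Write $D = \pi^*\divi(F) - \sum \gamma_eE_e$ with a section $F$ of
$\OO(\delta_1,\ldots,\delta_N)$. Then we have $F(o) \ne 0$,
$v_e(F) \ge \gamma_e$ and $c_e = \delta_{i(e)} - \gamma_e$.
In the chart at a vertex $p$, the section $F$ is a polynomial in
the $x_{p,j}$. Let $\Supp_p(F) \subseteq \NN^N$ be its set of
exponents.

Consider an edge $e$ of direction $i$ with endpoints $p,p'$.
Expand $F$ in the variables $x_{p,j}$ with $j \ne i$. The
coefficients $F_m$, where $m \in \NN^{N-1}$, are sections of
$\OO_{\PP^1}(\delta_i)$ that vanish to order at least
$\gamma_e - \sum a_{e,j}m_j$ at $x_i=1$. Thus, whenever
$F_m \ne 0$, we have
\begin{equation}
\label{eq:orders}
\ord_p(F_m) + \ord_{p'}(F_m)
\ \le \
c_e + \sum_{j \ne i} a_{e,j}m_j.
\end{equation}

Fix a path with vertices $o = p_0, p_1, \ldots$ and edges
$e_1,e_2,\ldots$. Let $u^k$ be the position of the game after $k$
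moves and $s_k$ the linear move along $e_k$. Define
$$
\varphi_k \colon \RR^N_{\ge 0} \to \RR,
\qquad
\omega \ \mapsto \
\max\,\{\<u^k - m,\omega\>; \ m \in \Supp_{p_k}(F)\}.
$$
These functions are convex and piecewise linear, and $F(o) \ne 0$
gives $\varphi_0 = 0$. It suffices to show $\varphi_k \ge 0$, since
evaluating at the unit vectors then yields $u^k \in \RR^N_{\ge 0}$.

Set $\zeta^0 := (1,\ldots,1)$ and $\zeta^k := s_k^*\zeta^{k-1}$.
With $i := i(e_k)$, the transpose $s_k^*$ acts by
$$
\zeta_i \ \mapsto \ -\zeta_i,
\qquad\qquad
\zeta_j \ \mapsto \ \zeta_j + a_{e_k,j}\zeta_i
\quad \text{for } j \ne i.
$$
By induction, the sum of any two different coordinates of
$\zeta^k$ is positive and, for $k \ge 1$, the coordinate $i(e_k)$
of $\zeta^k$ is negative, whereas all the others are positive.

We prove by induction that $\varphi_k$ is nonnegative and
nonincreasing in the direction $\zeta^k$. Let $k \ge 1$ and
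$i := i(e_k)$. On the facet $\{\omega_i=0\}$ of the orthant,
$\varphi_{k-1}$ and $\varphi_k$ agree. Take a general point $\omega$
of the relative interior of this facet. Then $\<m,\omega\>$
attains its minimum over all $m \in \NN^{N-1}$ with $F_m \ne 0$ at
a single $m$. Consequently, near $\omega$ we have
$\varphi_{k-1} = \<b,\cdot\>$ and $\varphi_k = \<b',\cdot\>$, where
$b_j = b'_j = u^k_j - m_j$ for $j \ne i$ and
$$
b_i \ = \ u^{k-1}_i - \ord_{p_{k-1}}(F_m),
\qquad\qquad
b'_i \ = \ u^k_i - \ord_{p_k}(F_m).
$$
Inequality~\eqref{eq:orders} says $b'_i \ge (s_kb)_i$.
As $\zeta^k_i$ is negative, we obtain
$$
\<b',\zeta^k\> \ \le \ \<s_kb,\zeta^k\> \ = \ \<b,\zeta^{k-1}\> \ \le \ 0.
$$
The last inequality is the induction hypothesis; note that
$\zeta^{k-1}$ points into the orthant at $\omega$.
Thus, the convex function $t \mapsto \varphi_k(\omega - t\zeta^k)$
has nonnegative value and nonnegative right derivative at $t=0$.
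So it is nonnegative and nondecreasing for as long as
$\omega - t\zeta^k$ stays in the orthant. By the signs of the
coordinates of $\zeta^k$, every point of the orthant has the form
$\omega - t\zeta^k$ with $\omega$ in the facet and $t \ge 0$.
The claim for $\varphi_k$ follows by continuity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
The implication ``$\Rightarrow$'' follows from
Lemma~\ref{lem:upper}, because the admissible families form a
closed convex cone. For the converse, we construct an ideal sheaf
which is trivial at $o$ and whose removal makes $D(\delta,c)$ nef.

\emph{Step 1: reductions.}
Since $\Nef(Z,o)$ is closed, we may assume that $\delta$ and $c$
are rational and that $c = c' + c''$, where $c'$ is admissible and
all $c''_e$ are at least some $\varepsilon > 0$.
By Lemma~\ref{lem:growth}, the game for $c''$ stays nonnegative,
and its $k$-th move produces a coordinate of size at least
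$k\varepsilon$. Hence $c$ is admissible, and there is an
$\ell \ge 2$ such that for every path $w$ of length $\ell$, two
coordinates of $u(w)$ are at least $\delta/2$.
Set $\gamma_e := \delta - c_e$ and note
$$
0 \ < \ \gamma_e/a_{e,j} \ \le \ \delta/2.
$$
After multiplying $(\delta,c)$ by a suitable integer,
$D := D(\delta,c)$ is Cartier, and the numbers $\delta/2$ and
$\gamma_e/a_{e,j}$ as well as the coordinates of $u(w)$ for the
finitely many paths of length at most $\ell$ are integers
divisible by the Cartier indices of all $G_{p,j}$.

\emph{Step 2: monomial sections.}
The sections of $D$ are the sections $F$ of
$\OO(\delta,\ldots,\delta)$ with $v_e(F) \ge \gamma_e$ for all $e$.
A monomial satisfies the condition at an edge $e$ with endpoint
$p$ as soon as it is divisible by $x_{p,j}^{\delta/2}$ for some
$j \ne i(e)$. Let $\mathfrak{b} \subseteq \OO_Z$ be the base ideal
of $D$ and $C \subseteq Z$ the union of the curves $C_e$.

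Given $z \in P \setminus \pi(C)$, take the monomial which does not
vanish at $z$ and has exponent $\delta/2$ in each variable $x_j$
with $x_j(z) \ne 0,\infty$. By the above observation, it is a
section of $D$. Next, let $e$ be an edge of direction $i$ with
endpoint $p$. For $j \ne i$, consider the monomial given in the
chart at $p$ by
$$
x_{p,i}^{\delta/2}\, x_{p,j}^{\gamma_e/a_{e,j}}.
$$
It has $v_e$-value $\gamma_e$, and it satisfies the conditions at
the other edges by the above observation. So it is a section of
$D$, and its divisor equals $(\gamma_e/a_{e,j})G_{p,j}$ near $E_e$
and near the points of $C_e$ that are not vertices. The divisors
$G_{p,j}$ with $j \ne i$ intersect in $C_e$. Altogether,
$\mathfrak{b}$ is trivial outside $C$.
Finally, $(x_{p,j}x_{p,j'})^{\delta/2}$ is a section of $D$ for any
$j \ne j'$.

For a vertex $p$ of $\Gamma$, let $Z_p \subseteq Z$ be the open set
obtained by removing the other vertices of $\Gamma$ and the curves
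$C_e$ not passing through $p$. These sets cover $Z$, and the
sections just listed show
\begin{equation}
\label{eq:inb}
\OO\left(-\tfrac{\delta}{2}G_{p,j} - \tfrac{\delta}{2}G_{p,j'}\right)
\ \subseteq \ \mathfrak{b}
\quad \text{on } Z_p,
\qquad \text{whenever } j \ne j'.
\end{equation}

\emph{Step 3: the ideal.}
On $Z_p$, define the ideal sheaf
$$
\mathfrak{a}_p
\ := \
\mathfrak{b} + \sum_w \OO\Bigl(-\sum_{j=1}^N u(w)_jG_{p,j}\Bigr),
$$
where $w$ runs through the paths of length at most $\ell$ ending
at $p$. Now let $w$ be a path of length at most $\ell$ whose last
edge $e$ has direction $i$ and leads from $p$ to $p'$, and let
$w^-$ be $w$ with this last step removed. Consider the effective
Cartier divisor
$$
B_w \ := \ u(w^-)_iG_{p,i} + u(w)_iG_{p',i} + \sum_{j \ne i}u(w)_jG_{p,j}.
$$
The rule of the game says precisely that $(D-B_w)\cdot C_e = 0$.
We claim that, at the points of $C_e$ where they are defined, the
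ideals $\mathfrak{a}_p$ and $\mathfrak{a}_{p'}$ both agree with
\begin{equation}
\label{eq:alongC}
\mathfrak{b} + \sum_w \OO(-B_w),
\end{equation}
the sum being taken over the paths of length at most $\ell$ with
last edge $e$, traversed in either direction. Indeed, a path
ending at $p$ either has last edge $e$, or has length less than
$\ell$ and can be extended by $e$, or has length $\ell$ and then
contributes nothing by~\eqref{eq:inb}. Conversely, for every $w$
in~\eqref{eq:alongC}, one of $w$, $w^-$ ends at $p$.
Since $G_{p',i}$ meets $C_e$ only in $p'$, this proves the claim
for $p$, and likewise for $p'$. So the $\mathfrak{a}_p$ glue to an
ideal sheaf $\mathfrak{a} \supseteq \mathfrak{b}$ on $Z$.
Thanks to the empty path, $\mathfrak{a}$ is trivial at $o$.

\emph{Step 4: nefness.}
Let $\varrho \colon Z' \to Z$ be the normalized blow-up of
$\mathfrak{a}$, and write $\mathfrak{a}\OO_{Z'} = \OO(-E)$.
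We show that $D' := \varrho^*D - E$ is nef.
Let $Y \subseteq Z'$ be an irreducible curve. If $\varrho(Y)$ is a
point, then $D' \cdot Y > 0$ by relative ampleness of $-E$.
All sections of $D$ give sections of $D'$, and for
$\varrho(Y) \not\subseteq C$, one of them does not vanish
identically on~$Y$. In the remaining case, $\varrho(Y) = C_e$ holds
for some $e$. By~\eqref{eq:alongC}, the line bundle $\OO(D')|_Y$ is
then a quotient of a direct sum of copies of $\OO_Y$ and of the
line bundles $\varrho^*\OO(D-B_w)|_Y$. All these have degree zero,
and thus $D' \cdot Y \ge 0$.

As $E$ is effective and misses $o$, the class $\varrho^*D = D'+E$
lies in $\Nef(Z',o)$. Lemma~\ref{lem:basic}~(ii) gives
$D \in \Nef(Z,o)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Encoding polynomials}
\label{sec:encode}

This section is elementary. We write $\mathcal{P}_{d,k}$ for the
space of real polynomials of degree at most $k$ in $d$ variables
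and prove the following.

\begin{proposition}
\label{prop:encode}
For any $d,k \ge 1$, there are a graph $\Gamma$ with weights as in
Construction~\ref{constr:game} and an affine linear map
$g \mapsto c(g)$, defined over $\QQ$, from $\mathcal{P}_{d,k}$ to
the families of constants such that for $\|g\| \le 1$ we have
$$
c(g) \text{ is admissible}
\quad \iff \quad
g \ge 0 \text{ on } \ZZ^d.
$$
\end{proposition}

The graph is a chain of loops. The position of the game stores a
polynomial, running around a loop shifts one of its variables, and
the last edge evaluates it at the origin. The difficulty is that
admissibility concerns all paths, also those that run backwards.
We arrange that the first backward step produces a very large
coordinate, after which no negative number can occur.

\begin{construction}[The data]
\label{constr:data}
Set $q := d+1$ and $V := \mathcal{P}_{q,k} \times \RR^q$.
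We write elements of $V$ as $y = (f,h)$ and use the coefficients
of $f$ together with $h_1,\ldots,h_q$ as coordinates
$y_1,\ldots,y_s$. For $l = 1,\ldots,q$, let $T_l$ be the linear
automorphism of $V$ that halves $h_l$, keeps the other coordinates
of $h$ and replaces $f$ with
$$
\tfrac12\, f\left(m_1,\ldots,m_l+\tfrac12,\ldots,m_q\right).
$$
With a rational $\eta > 0$, we associate to $g \in \mathcal{P}_{d,k}$
the element
$$
y(g) \ := \ (f_g,(1,\ldots,1)) \ \in \ V,
\qquad
f_g \ := \ \eta\, g(m_2-m_1,\ldots,m_q-m_1).
$$
Shifting makes the coefficients of a polynomial grow only
polynomially. So we can fix $\eta$ such that
\begin{equation}
\label{eq:bounded}
\|T_1^{\nu_1}\cdots T_q^{\nu_q}\,y(g)\| \ \le \ 1
\qquad
\text{for all } \nu \in \NN^q \text{ and } \|g\| \le 1.
\end{equation}
Set $n := 4s$, and let $\Lambda_1,\ldots,\Lambda_n$ be the list of
linear forms $y_1,-y_1,\ldots,y_s,-y_s$, written down twice in a row.
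\end{construction}

\begin{construction}[The graph]
\label{constr:graph}
Set $N := n+2q$. Starting at the origin of the cube, we append for
$l = 1,\ldots,q$ in turn the following oriented pieces:
\begin{itemize}
\item
the $l$-th \emph{ramp}, consisting of $n$ consecutive edges of
directions $1,\ldots,n$,
\item
the $l$-th \emph{gate}, an edge of direction $n+2l-1$, whose
endpoint is the $l$-th \emph{hub},
\item
the $l$-th \emph{loop}, the cycle at the hub with directions
$1,\ldots,n,1,\ldots,n$,
\item
the $l$-th \emph{exit}, the edge of direction $n+2l$ starting at
the hub.
\end{itemize}
The last $2q$ coordinates keep the ramps and loops apart from each
other. In the resulting graph $\Gamma$, the hubs have valence four,
and all other vertices have valence at most two.
\end{construction}

\begin{construction}[The positions]
\label{constr:positions}
Set $\kappa := 1/24$, and let $\theta_1,\ldots,\theta_q$ be rational
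numbers in $(0,1/2]$. For $y \in V$, $t \in \RR$, $1 \le l \le q$
and $0 \le j \le n$, we define vectors $R_{l,j}(y)$ and
$L_{l,j}(y,t)$ in $\RR^N$. Their last $2q$ coordinates are zero,
and for $i \le n$ we set
\begin{align*}
R_{l,j}(y)_i
\ &:= \
\begin{cases}
1 + \Lambda_i(y) + \kappa\theta_l^{\,i-1}, & i \le j,\\
1 + \Lambda_i(y), & i > j, \ l \ge 2,\\
0, & i > j, \ l = 1,
\end{cases}
\\
L_{l,j}(y,t)_i
\ &:= \
\begin{cases}
1 + \Lambda_i(T_ly) + \kappa t\theta_l^{\,n+i-1}, & i \le j,\\
1 + \Lambda_i(y) + \kappa t\theta_l^{\,i-1}, & i > j.
\end{cases}
\end{align*}
If $y$ and $T_ly$ have norm at most one and $0 \le t \le 1$, then
these vectors lie in $[0,3]^N$. We have $R_{1,0}(y)=0$ and
$$
R_{l,n}(y) = L_{l,0}(y,1),
\quad
L_{l,n}(y,t) = L_{l,0}(T_ly,\theta_l^{\,n}t),
\quad
L_{l,0}(y,0) = R_{l+1,0}(y),
$$
the last identity for $l<q$.
\end{construction}

\begin{lemma}
\label{lem:weights}
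There are an integer $M \ge 2$ and a number $\theta_0 \in (0,1/2]$
with the following property, where $K := 9MN$. For all
$\theta_1,\ldots,\theta_q \le \theta_0$, one can choose weights on
$\Gamma$ and constants $c(g)$, affine linear in $g$ and defined over
$\QQ$, such that the following hold for all $y = (f,h) \in V$,
$t \in \RR$ and $\|g\| \le 1$.
\begin{enumerate}
\item
The move along the edge of direction $j$ of the $l$-th ramp sends
$R_{l,j-1}(y)$ to $R_{l,j}(y)$; for $l=1$, this is only required
for $y = y(g)$.
\item
The moves along the two edges of direction $j$ of the $l$-th loop
send $L_{l,j-1}(y,t)$ to $L_{l,j}(y,t)$. Of the numbers
$\theta_1,\ldots,\theta_q$, only $\theta_l$ enters their weights.
\item
Applied to $L_{l,0}(y,t)$, the move along the $l$-th gate produces
the coordinate $4K(1-h_l) - \sigma_l(1-t)$ with a fixed
$\sigma_l \in [0,K]$.
\item
Applied to $L_{l,0}(y,0)$, the move along the $l$-th exit produces
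the coordinate $0$ if $l<q$, and $f(0)$ if $l=q$.
\item
Every edge $e$ satisfies $c_e(g) \ge -Ka_e/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider an edge of direction $j$ in a loop, or in a ramp other
than the first. The required identity has the form
$$
u_j + u'_j \ = \ c_e + \sum_{i \ne j}a_{e,i}u_i,
$$
where $u$ and $u'$ are the prescribed positions before and after
the move. Let $\psi_i \in V^*$ be the part of $u_i$ that is linear
in $y$, and let $\psi$ be that of $u_j+u_j'$. These forms do not
depend on the $\theta_l$. One of the two halves of
$\{1,\ldots,n\}$ does not contain $j$. So the $\psi_i$ with
$i \ne j$ include a basis of $V^*$ together with its negative.
Hence we find rational numbers $\alpha_i$ and $\beta_i$ with
$$
\sum_{i \ne j}\alpha_i\psi_i \ = \ \psi,
\qquad\qquad
\sum_{i \ne j}\beta_i\psi_i \ = \ 0,
\qquad\qquad
\beta_i \ > \ 0.
$$
For any $\vartheta$, the weights $a_{e,i} := \alpha_i + \vartheta\beta_i$
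make the terms in $y$ agree. Choose integers $\vartheta_0$ and
$M \ge 2$ such that, for all these edges and all
$\vartheta \ge \vartheta_0$,
\begin{equation}
\label{eq:comparable}
3 \ \le \ a_{e,i} \ \le \ Ma_e
\qquad \text{for all } i \ne i(e).
\end{equation}
For ramp edges, we take $\vartheta = \vartheta_0$. For an edge of the
$l$-th loop, the terms in $t$ agree if and only if
$$
\sum_{\nu=1}^{n-1} a_{e,j+\nu}\,\theta_l^{\,\nu} \ = \ 1 + \theta_l^{\,n},
$$
where $j+\nu$ is read modulo $n$ in $\{1,\ldots,n\}$. This equation
has a unique rational solution $\vartheta$, which tends to infinity
as $\theta_l \to 0$. We choose $\theta_0$ so small that always
$\vartheta \ge \vartheta_0$. In both cases, $c_e$ is then determined
by comparing constant terms.

On the first ramp, we take all weights equal to $3$ and define
$c_e(g)$ by the identity required in~(i). These are the only
constants that depend on $g$.

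On the $l$-th gate, we take all weights equal to $8K$, except for
the weight $12K$ at one index $i$ with $\Lambda_i = -h_l$. Set
$$
\sigma_l \ := \ \sum_{i=1}^n a_{e,i}\kappa\theta_l^{\,i-1}
\ \le \ 24K\kappa \ = \ K,
\qquad\qquad
c_e \ := \ 4K - \sigma_l - \sum_{i=1}^n a_{e,i}.
$$
As the $\Lambda_i$ sum up to zero, this gives~(iii).
On the exits, we take all weights equal to $3$, except, on the last
exit, for the weight $4$ at one index $i$ with $\Lambda_i(y) = f(0)$.
With $c_e := -\sum_{i \le n}a_{e,i}$, we obtain~(iv).

Now~\eqref{eq:comparable} holds for every edge. Moreover, each move
sends some vector of $[0,3]^N$ to a nonnegative vector: take
$y = y(g)$ on the first ramp and $y = y(0)$ elsewhere, with $t=0$
for the exits and $t=1$ otherwise. This yields
$c_e(g) \ge -3\sum_i a_{e,i} \ge -3MNa_e$, which is~(v).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:encode}]
Let $\Theta_l \ge 1$ be a bound for the operator norm of the
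composition of the linear moves around the $l$-th loop, chosen in
dependence on $\theta_l$ alone. We fix $\theta_q,\ldots,\theta_1$ in
this order, each at most $\theta_0$ and so small that
\begin{equation}
\label{eq:theta}
\kappa\theta_l^{-1} \ \ge \ K + \|T_l^{-1}\|,
\qquad\qquad
\theta_l^{\,2n}\,\Theta_{l+1}\cdots\Theta_q \ < \ 4^{-q},
\end{equation}
where $\|T_l^{-1}\|$ is the operator norm. Take the weights and
constants of Lemma~\ref{lem:weights}, and let $\|g\| \le 1$.

\emph{Forward paths.}
Call a path \emph{forward} if it follows the orientation of
Construction~\ref{constr:graph}. Consider the $l$-th stage of the
game, started at the position $R_{l,0}(y)$, where $y$ is as
in~\eqref{eq:bounded} and satisfies $h_l=1$; for $l=1$, we have
$y=y(g)$. The ramp and the gate lead to $L_{l,0}(y,1)$. After $m_l$
turns around the loop, the position is
$$
L_{l,0}\bigl(T_l^{2m_l}y,\,\theta_l^{\,2nm_l}\bigr)
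\ = \
L_{l,0}\bigl(T_l^{2m_l}y,\,0\bigr) + \theta_l^{\,2nm_l}z_l,
$$
with $z_l := \kappa\,(1,\theta_l,\ldots,\theta_l^{\,n-1},0,\ldots,0)$.
When the path takes the exit, we split off the second summand as
the $l$-th \emph{residue}. From then on, the residue is subject to
the linear moves, and the first summand, the \emph{main part}, to
the affine ones. For $l<q$, the exit sends the main part to
$R_{l+1,0}(T_l^{2m_l}y)$, and the next stage begins. At any time,
the position of the game is the sum of the main part and the
residues split off so far.

The maximum of $z_l$ is attained at the first coordinate, which is
not the direction of the exit. By Lemma~\ref{lem:growth}, a residue
therefore stays nonnegative along every continuation of the path,
forward or not. By~\eqref{eq:bounded}, the main part stays in
$[0,3]^N$ along forward paths, apart from the coordinate produced
by the last exit. For the forward path that makes $m_l$ turns
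around the $l$-th loop and ends with the last exit, this
coordinate of the full position is
\begin{equation}
\label{eq:test}
4^{-(m_1+\cdots+m_q)}f_g(m) + \sum_{l=1}^q \varepsilon_l(m),
\end{equation}
where the contributions $\varepsilon_l(m)$ of the residues satisfy,
with a constant $C_0$ independent of $m \in \NN^q$,
$$
0 \ \le \ \varepsilon_l(m) \ \le \
C_0\,\theta_l^{\,2nm_l}\,\Theta_{l+1}^{m_{l+1}}\cdots\Theta_q^{m_q}.
$$

\emph{Other paths.}
The first step of a path against the orientation starts at a hub,
say the $l$-th one, and there are two possibilities.
If the path has just arrived through the gate, then it runs
backwards along the last edge of the loop. The main part
$L_{l,0}(y,1) = L_{l,n}(T_l^{-1}y,\theta_l^{-n})$ is sent to
$L_{l,n-1}(T_l^{-1}y,\theta_l^{-n})$, because moves are involutions.
By~\eqref{eq:theta}, the new coordinate is
$$
1 + \Lambda_n(T_l^{-1}y) + \kappa\theta_l^{-1} \ \ge \ K.
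$$
If the path has just completed a turn around the loop, then it
runs backwards through the gate. The main part is $L_{l,0}(y,t)$
with $h_l \le 1/4$ and $0 \le t \le 1$, and its new coordinate is at
least $3K-K$ by Lemma~\ref{lem:weights}~(iii).

In both cases, the main part is now nonnegative, and its maximum
$U \ge K$ is attained at the coordinate changed last.
By Lemma~\ref{lem:weights}~(v), every edge $e$ satisfies
$$
(a_e-1)U + c_e(g) \ \ge \ \tfrac23 a_eU - U \ \ge \ U.
$$
So Lemma~\ref{lem:growth} shows that this situation persists along
the rest of the path. In particular, no negative coordinate occurs.

\emph{Conclusion.}
We have seen that $c(g)$ is admissible if and only
if~\eqref{eq:test} is nonnegative for all $m \in \NN^q$. This holds
if $g \ge 0$ on $\ZZ^d$. If $g(m')<0$ for some $m' \in \ZZ^d$, take
$m := (0,m') + \nu\,(1,\ldots,1)$ with $\nu$ large. Then
$f_g(m) = \eta\,g(m')$, and the first term of~\eqref{eq:test} is a
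fixed negative multiple of $4^{-q\nu}$. By~\eqref{eq:theta}, the
other terms are $o(4^{-q\nu})$. So~\eqref{eq:test} is negative for
large $\nu$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Sections of movable cones}
\label{sec:mov}

We now pass from local nef cones to movable cones and prove the
main result. Two facts on a smooth projective variety $X$ are
needed. The first concerns the asymptotic order of vanishing
$v(\|L\|)$ along a divisorial valuation $v$, where the double bars
are the customary notation and not a norm.
By~\cite[Thms.~A and~B]{ELMNP}, it is a continuous function on the
big cone, and it is positive at a big class $L$ if and only if the
center of $v$ lies in the restricted base locus $\mathbf{B}_-(L)$.
In particular, for a point $x \in X$ and a big class~$L$, we have
\begin{equation}
\label{eq:elmnp}
\ord_x(\|L\|) \ = \ 0
\quad \Longrightarrow \quad
L \ \in \ \Nef(X,x).
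\end{equation}
The second fact is~\cite[Cor.~11.2.13]{La}: if $H$ is very ample and
$B$ is a big divisor on $X$, then
\begin{equation}
\label{eq:nadel}
\OO(K_X + (\dim(X)+1)H + B) \otimes \mathcal{J}(\|B\|)
\quad \text{is globally generated}.
\end{equation}
Here, the asymptotic multiplier ideal $\mathcal{J}(\|B\|)$ is trivial
outside the stable base locus of $B$.

\begin{lemma}
\label{lem:tomov}
Let $Y$ be a smooth projective variety, $o \in Y$ a point and $A$ an
ample divisor. Consider the bundle of one-dimensional quotients
$$
W \ := \ \PP(\OO \oplus \OO(A) \oplus \OO(A)) \ \to \ Y
$$
with tautological class $\xi$, and identify $Y$ with the section
given by the quotient $\OO$. Let $\varrho \colon X \to W$ be the
blow-up at $o$. Let $D \in N^1(Y)_\RR$ and $t>0$ be such that $D+tA$
is ample. Then $L := t\xi + D$ is big on $W$, and
$$
\varrho^*L \ \in \ \Mov(X)
\quad \iff \quad
D \ \in \ \Nef(Y,o).
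$$
\end{lemma}

\begin{proof}
For small $\varepsilon>0$, the class $L$ is the sum of the effective
class $(t-\varepsilon)(\xi-A)$ and the ample class
$\varepsilon\xi + D + (t-\varepsilon)A$. So it is big.
If $t$ and $D$ are integral, then
$$
\Gamma(W,\OO(L))
\ = \
\bigoplus_{j=0}^t \Gamma(Y,\OO(D+jA))^{\oplus (j+1)}.
$$
If $D+tA$ is base point free, then the sections with $j=t$ have no
common zero outside the subvariety $Y \subseteq W$ of codimension
two. If moreover $D$ has a section not vanishing at $o$, then $o$ is
not a base point of $L$, and $\varrho^*L$ is movable.
Lemma~\ref{lem:basic}~(i) and approximation give ``$\Leftarrow$''.

Conversely, let $\varrho^*L$ be movable, and let $E \subseteq X$ be
the exceptional divisor. By Lemma~\ref{lem:basic}~(i) and continuity,
$\ord_o(\|L\|) = \ord_E(\|\varrho^*L\|)$ vanishes.
So~\eqref{eq:elmnp} gives $L \in \Nef(W,o)$. Restricting to $Y$,
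where $\xi$ is trivial, we obtain $D \in \Nef(Y,o)$.
\end{proof}

\begin{theorem}
\label{thm:pos}
For any $d,k \ge 1$, there are a smooth projective rational variety
$X$, defined over $\QQ$, and a linear map
$\lambda \colon \RR \times \mathcal{P}_{d,k} \to N^1(X)_\RR$, defined
over $\QQ$, such that
$$
\lambda^{-1}(\Mov(X))
\ = \
\{(\mu,g); \ \|g\| \le \mu \text{ and } g \ge 0 \text{ on } \ZZ^d\}.
$$
Moreover, $\lambda(\mu,g)$ is big whenever $\|g\| < \mu$.
\end{theorem}

\begin{proof}
Take the weighted graph and the constants $c(g)$ from
Proposition~\ref{prop:encode}, and let $Z$ be the variety of
Construction~\ref{constr:Z}. Choose an integer $\delta$ with
$|c_e(g)| < \delta/2$ for all $e$ and all $\|g\| \le 1$.
Let $Y \to Z$ be a projective resolution over $\QQ$ which is an
isomorphism over the smooth point $o$, and let $D_g$ be the pullback
of $D(\delta,c(g))$. For $\|g\| \le 1$,
Propositions~\ref{prop:criterion} and~\ref{prop:encode} together
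with Lemma~\ref{lem:basic}~(ii) give
$$
D_g \ \in \ \Nef(Y,o)
\quad \iff \quad
g \ge 0 \text{ on } \ZZ^d.
$$
Choose an ample divisor $A$ over $\QQ$ such that $D_g + A$ is ample
for all $\|g\| \le 1$, and let $X'$ be the variety of
Lemma~\ref{lem:tomov}. There is a unique linear map
$\lambda' \colon \RR \times \mathcal{P}_{d,k} \to N^1(X')_\RR$ with
$\lambda'(1,g) = \varrho^*(\xi + D_g)$, and it is defined over $\QQ$.
For $\|g\| \le \mu$, the class $\lambda'(\mu,g)$ is movable exactly
when $g \ge 0$ on $\ZZ^d$, and it is big if $\mu>0$.

Finally, let $X$ be the product of $X'$ with two copies of $\PP^1$
for each coefficient $g_\alpha$ of~$g$. Define $\lambda(\mu,g)$ to be
$\lambda'(\mu,g)$ on $X'$ and to have the degrees $\mu \pm g_\alpha$
on these copies. The assertion follows from
$\Mov(X' \times \PP^1) = \Mov(X') \times \RR_{\ge 0}$, a consequence
of the K\"unneth formula.
\end{proof}

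The next statement provides the restriction which all movable cones
obey.

\begin{proposition}
\label{prop:effclosed}
Every rational section of the movable cone of a smooth projective
variety $X$ is pointed and effectively closed.
\end{proposition}

\begin{proof}
The cone $\Mov(X)$ is pointed, because the pseudoeffective cone is.
Preimages of effectively closed sets under rational linear maps are
effectively closed. So it suffices to treat $\Mov(X)$ itself, in the
coordinates given by divisors $D_1,\ldots,D_b$ forming a basis of
$N^1(X)_\RR$. Write $D(z) := \sum z_iD_i$. Fix a very ample $H$ and an
ample $A$ such that $A + D(z)$ is ample for all $\|z\| \le 1$.
Call $m \in \ZZ^b$ \emph{good} if the base locus of
$$
K_X + (\dim(X)+1)H + A + D(m)
$$
has codimension at least two. We claim that $D(z)$ is movable if and
only if, for all integers $\nu \ge 1$, every $m \in \ZZ^b$ with
$\|m - \nu z\|<1$ is good.

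If the condition holds, then we divide by $\nu$ and pass to the
limit. Conversely, let $D(z)$ be movable and $\|m-\nu z\|<1$. Then
$B := A + D(m)$ is the sum of a movable and an ample class. So it is
big, and by Lemma~\ref{lem:basic}~(i), its stable base locus has
codimension at least two. By~\eqref{eq:nadel}, the vector $m$ is good.

Consequently, the complement of $\Mov(X)$ is the union of the open
boxes $\nu^{-1}(m + (-1,1)^b)$, where $\nu \ge 1$ and $m$ is not good.
The variety $X$ and the finitely many divisors involved are defined
over a finitely generated extension of $\QQ$. Over such a field,
spaces of sections and dimensions of base loci are computable by
Gr\"obner basis methods. Hence goodness is decidable, and the boxes
can be listed.
\end{proof}

\begin{theorem}
\label{thm:main}
For every $r \ge 1$, there is a smooth projective rational variety
$X_r$, defined over $\QQ$, such that for any convex cone
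$\Sigma \subseteq \RR^r$ the following are equivalent.
\begin{enumerate}
\item
$\Sigma$ is a rational section of the movable cone of some smooth
projective variety.
\item
$\Sigma$ is a rational section of $\Mov(X_r)$.
\item
$\Sigma$ is pointed and effectively closed.
\end{enumerate}
Moreover, given any pointed closed convex cone
$\Sigma' \supseteq \Sigma$, the linear map in~(ii) can be chosen to
send $\Sigma' \setminus \{0\}$ into the big cone.
\end{theorem}

\begin{proof}
The Davis--Putnam--Robinson--Matiyasevich theorem~\cite{Ma} states
that every recursively enumerable set of tuples of integers is the
projection of the set of integral zeros of a polynomial with integer
coefficients. We apply it to a universal recursively enumerable
subset of $\NN \times \ZZ^r$. This gives $d \ge r$ and a polynomial
$Q$ over $\ZZ$ in $1+d$ variables such that every recursively
enumerable subset of $\ZZ^r$ has the form
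$$
S_\nu \ := \ \{m \in \ZZ^r; \ Q(\nu,m,m')=0 \text{ for some } m' \in \ZZ^{d-r}\}
$$
with a suitable $\nu \in \NN$. Let $X_r$ and $\lambda$ be the variety
and the map of Theorem~\ref{thm:pos} for this $d$ and
$k := 2\deg(Q)+2$.

In view of Proposition~\ref{prop:effclosed}, we only have to show
that~(iii) implies~(ii), together with the supplement. If no
$\Sigma'$ is given, take $\Sigma' := \Sigma$. Consider
$$
S \ := \ \{m \in \ZZ^r; \ \<m,z\> > 0 \text{ for all } z \in \Sigma \setminus \{0\}\}.
$$
A vector $m$ lies in $S$ if and only if the compact set of all $z$
with $\|z\|=1$ and $\<m,z\> \le 0$ is covered by finitely many of the
boxes listed for $\RR^r \setminus \Sigma$. Thus, $S$ is recursively
enumerable, and $S = S_\nu$ holds for some $\nu$. As $\Sigma$ is closed
and pointed, its dual cone has nonempty interior, and $S$ is the set
of lattice points in this interior. Hence
$$
\Sigma \ = \ \{z \in \RR^r; \ \<m,z\> \ge 0 \text{ for all } m \in S\}.
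$$

Choose a rational linear form $\chi$ with $\chi(z) \ge \|z\|$ on
$\Sigma'$. For $z \in \RR^r$, define $g_z \in \mathcal{P}_{d,k}$ by
$$
g_z(m,m')
\ := \
\<m,z\> + \chi(z)\,(m_1^2+\cdots+m_r^2)\,Q(\nu,m,m')^2.
$$
If $g_z \ge 0$ on $\ZZ^d$, then $\<m,z\> \ge 0$ for all $m \in S$, and
thus $z \in \Sigma$. Conversely, let $z \in \Sigma$. At an integral
zero of $Q(\nu,\cdot,\cdot)$, we have $g_z = \<m,z\> \ge 0$. At any
other integral point, the second summand is at least
$\|z\|\sum|m_i|$, so that again $g_z \ge 0$.

The map $z \mapsto g_z$ is linear and defined over $\QQ$. For a large
integer $C$, we have $\|g_z\| < C\chi(z)$ on $\Sigma' \setminus \{0\}$.
By Theorem~\ref{thm:pos}, the linear map
$$
\RR^r \ \to \ N^1(X_r)_\RR,
\qquad\qquad
z \ \mapsto \ \lambda(C\chi(z),g_z)
$$
sends $\Sigma' \setminus \{0\}$ to big classes, and the preimage of
$\Mov(X_r)$ is $\Sigma$. Its kernel is contained in the pointed cone
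$\Sigma$ and therefore is trivial.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Applications}
\label{sec:appl}

We draw three consequences of Theorem~\ref{thm:main}. The first
concerns the movable thresholds $\tau(L,D)$ from the introduction,
where $L$ and $D$ are integral divisors and $L$ is movable. A real
number $\alpha$ is \emph{upper semicomputable} if the rational
numbers greater than $\alpha$ form a recursively enumerable set.

\begin{corollary}
\label{cor:threshold}
A real number is a movable threshold on a smooth projective variety
if and only if it is nonnegative and upper semicomputable. Every such
number equals $\tau(L,D)$ for a big movable divisor $L$ and a divisor
$D$ on $X_2$.
\end{corollary}

\begin{proof}
The rational numbers greater than $\tau(L,D)$ are the rational $t>0$
with $L+tD \notin \Mov(X)$. By Proposition~\ref{prop:effclosed}, they
can be listed. Conversely, let $\alpha \ge 0$ be upper semicomputable.
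The complement of the pointed cone
$$
\Sigma \ := \ \{(s,t) \in \RR^2_{\ge 0}; \ t \le \alpha s\}
$$
is the union of the open half-planes $\{s<0\}$, $\{t<0\}$ and
$\{t > \beta s\}$, where $\beta>\alpha$ is rational. So $\Sigma$ is
effectively closed, and $\Sigma = \lambda^{-1}(\Mov(X_2))$ holds with
a map $\lambda$ as in Theorem~\ref{thm:main}. After clearing
denominators, $L := \lambda(1,0)$ and $D := \lambda(0,1)$ are as
required.
\end{proof}

\begin{remark}
Let $S \subseteq \NN$ be the halting set. Then
$1 - \sum_{j \in S}2^{-j-1}$ is upper semicomputable, but no algorithm
computes its digits. So there is a single pair of divisors whose
movable threshold cannot be computed. This is a phenomenon of the
boundary of the movable cone. If $L$ is an interior point, then
Lemma~\ref{lem:basic}~(i) allows us to approximate $\tau(L,D)$ from
below as well, and a finite threshold is computable.
\end{remark}

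The second consequence concerns the membership problem, which for a
Mori dream space amounts to checking finitely many linear inequalities.

\begin{corollary}
\label{cor:undec}
For every recursively enumerable set $S \subseteq \NN$, there are
divisors $D_0,D_1,D_2$ on $X_3$ such that all
$L_j := D_0 + jD_1 + j^2D_2$, where $j \in \NN$, are big and
$$
L_j \text{ is movable}
\quad \iff \quad
j \notin S.
$$
In particular, no algorithm decides whether a given big line bundle
on $X_3$ is movable.
\end{corollary}

\begin{proof}
Let $\Sigma$ be the cone of all $(z_0,z_1,z_2)$ in
$\Sigma' := \RR^3_{\ge 0}$ satisfying
$$
(2m^2-1)z_0 - 4mz_1 + 2z_2 \ \ge \ 0
\qquad \text{for all } m \in S.
$$
It is pointed and effectively closed. At $(1,j,j^2)$, the left hand
side equals $2(j-m)^2-1$. So this point lies in $\Sigma$ exactly for
$j \notin S$. Apply Theorem~\ref{thm:main} and clear denominators.
\end{proof}

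Finally, the cones of real algebraic geometry all occur.

\begin{example}
\label{ex:semialg}
Let $\Sigma \subseteq \RR^r$ be a closed pointed convex cone that is
semialgebraic over $\QQ$. By Tarski's decision procedure, we can test
whether a rational box misses $\Sigma$. So $\Sigma$ is effectively
closed, and thus a rational section of $\Mov(X_r)$. This applies to the
cone of nonnegative forms of any even degree in any number of
variables. By~\cite{Sc}, such a cone is in general not even a
projection of a linear section of a cone of positive semidefinite
matrices. In particular, it cannot be obtained in this way from the
movable cone of an abelian variety.
\end{example}

\begin{remark}
We have made no attempt to keep the dimension of $X_r$ small.
Moreover, the argument is specific to movable cones. It relies on
Step~2 in the proof of Proposition~\ref{prop:criterion}, where the
divisor has many sections away from a configuration of curves, and it
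gives no corresponding statement on the boundary of the pseudoeffective
cone.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ArDeHaLa}
I.~Arzhantsev, U.~Derenthal, J.~Hausen, A.~Laface:
\emph{Cox rings}.
Cambridge Stud. Adv. Math.~144, Cambridge University Press, 2015.

\bibitem{CaPe}
F.~Campana, T.~Peternell:
\emph{Algebraicity of the ample cone of projective varieties}.
J.~Reine Angew. Math.~407 (1990).

\bibitem{CaOg}
S.~Cantat, K.~Oguiso:
\emph{Birational automorphism groups and the movable cone theorem for
Calabi--Yau manifolds of Wehler type via universal Coxeter groups}.
Amer. J. Math.~137 (2015); arXiv:1107.5862.

\bibitem{Cu}
S.~D.~Cutkosky:
\emph{Zariski decomposition of divisors on algebraic varieties}.
Duke Math. J.~53 (1986).

\bibitem{ELMNP}
L.~Ein, R.~Lazarsfeld, M.~Musta\c{t}\u{a}, M.~Nakamaye, M.~Popa:
\emph{Asymptotic invariants of base loci}.
Ann. Inst. Fourier~56 (2006).

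\bibitem{HaKe}
J.~Hausen, S.~Keicher:
\emph{A software package for Mori dream spaces}.
LMS J. Comput. Math.~18 (2015).

\bibitem{HaKeWo}
J.~Hausen, S.~Keicher, R.~Wolf:
\emph{Computing automorphisms of Mori dream spaces}.
Math. Comp.~86 (2017), 2955--2974.

\bibitem{HoMe}
M.~Hochman, T.~Meyerovitch:
\emph{A characterization of the entropies of multidimensional shifts of
finite type}.
Ann. of Math.~171 (2010).

\bibitem{HuKe}
Y.~Hu, S.~Keel:
\emph{Mori dream spaces and GIT}.
Michigan Math. J.~48 (2000).

\bibitem{La}
R.~Lazarsfeld:
\emph{Positivity in algebraic geometry II}.
Springer, 2004.

\bibitem{Le}
J.~Lesieutre:
\emph{The diminished base locus is not always closed}.
Compos. Math.~150 (2014).

\bibitem{Ma}
Yu.~Matiyasevich:
\emph{Hilbert's tenth problem}.
MIT Press, 1993.

\bibitem{Mo}
S.~Mozes:
\emph{Reflection processes on graphs and Weyl groups}.
J.~Combin. Theory Ser.~A~53 (1990).

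\bibitem{Na}
N.~Nakayama:
\emph{Zariski-decomposition and abundance}.
MSJ Memoirs~14, 2004.

\bibitem{Po}
B.~Poonen:
\emph{Automorphisms mapping a point into a subvariety},
with an appendix by M.~Aschenbrenner.
J.~Algebraic Geom.~20 (2011).

\bibitem{Sc}
C.~Scheiderer:
\emph{Spectrahedral shadows}.
SIAM J. Appl. Algebra Geom.~2 (2018).

\bibitem{Ts}
H.~Tsuchihashi:
\emph{Higher-dimensional analogues of periodic continued fractions and
cusp singularities}.
Tohoku Math. J.~35 (1983).

\bibitem{Vi}
E.~B.~Vinberg:
\emph{Discrete linear groups generated by reflections}.
Izv. Akad. Nauk SSSR Ser. Mat.~35 (1971).

\bibitem{Ya}
T.~Yasuda:
\emph{The isomorphism problem of projective schemes and related
algorithmic problems}.
arXiv:2107.09277.

\end{thebibliography}

\end{document}
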